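\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{ques}{Question}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cl}{Claim}[section]
\newtheorem{prop}{Proposition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Non planar minimal spheres in all non round ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the round sphere is the only ellipsoid of $\R^4$ in which every minimal two-sphere is planar: all the others contain infinitely many non congruent, non planar, possibly branched minimal spheres. This answers a question of Yau for every ellipsoid. Unless the semi-axes are equal in pairs, we obtain one sphere for each integer $N\geq 2$, with explicit area bounds, and it is immersed if the ellipsoid is rotationally symmetric or nearly round. The proof maximizes the mass of a density on a long cylinder under constraints on spectral indices.
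\end{abstract}

\maketitle

Given semi-axes $a_1\geq a_2\geq a_3\geq a_4>0$, let
$$ \E := \left\{ x\in\R^4 \ ;\ \frac{x_1^2}{a_1^2}+\frac{x_2^2}{a_2^2}+\frac{x_3^2}{a_3^2}+\frac{x_4^2}{a_4^2}=1 \right\}. $$
A non constant harmonic map $\Sp^2\to\E$ is a conformal minimal immersion away from finitely many branch points \cite{SU81}. We call it a \emph{minimal sphere} if it is prime, that is, if it does not factor through a holomorphic self-map of $\Sp^2$ of degree at least $2$. Every non constant harmonic map $\Sp^2\to\E$ covers a minimal sphere, and a minimal sphere is determined by its image up to reparametrization \cite{GOR73}. It is \emph{planar} if its image lies in a hyperplane, as do the totally geodesic spheres $\E\cap\{x_i=0\}$. If $\E$ is round, all minimal spheres are planar, by a theorem of Almgren \cite{Alm66} (see also Calabi \cite{Cal67}).

\begin{ques}[Yau, 1987, \cite{Yau87} p.~127]\label{Q}
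Are all the minimal spheres of $\E$ planar?
\end{ques}

Negative answers have been given for ellipsoids far from the round one. Haslhofer and Ketover \cite{HK19} found a non planar embedded minimal sphere when $a_1$ is large, and Talipov \cite{Tal26} recently found three. For ellipsoids of revolution, Bettiol and Piccione \cite{BP21} obtained by bifurcation a number of embedded examples which tends to infinity as the ellipsoid degenerates. Petrides \cite{Pet23a} obtained embedded examples in a family of ellipsoids of revolution by eigenvalue optimization.

Close to the round sphere, the evidence pointed the other way. White \cite{Whi91} proved that a nearly round ellipsoid with distinct semi-axes contains no \emph{embedded} minimal sphere besides the four planar ones. As far as we know, no non planar minimal sphere was known in a nearly round ellipsoid, and no fixed ellipsoid was known to contain infinitely many non congruent ones.

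We read Question \ref{Q} in the generality of Almgren's theorem, where no embeddedness is assumed, and we answer it for all values of the semi-axes.

\begin{theo}\label{theomain}
All the minimal spheres of $\E$ are planar if and only if $\E$ is round. Every other ellipsoid contains infinitely many pairwise non congruent, non planar minimal spheres.
\end{theo}

Unless the semi-axes are equal in pairs, we prove a more precise statement.

\begin{theo}\label{theoN}
Assume that $a_1>a_2$ or $a_3>a_4$. For every integer $N\geq 2$ there is a non planar minimal sphere $\Phi_N:\Sp^2\to\E$ such that
\begin{equation}\label{eqarea}
4\pi N a_4^2\leq \operatorname{Area}(\Phi_N)\leq 4\pi N a_1^2 ,
\end{equation}
and the images of these spheres are pairwise distinct. All the maps $\Phi_N$ are immersions in each of the following cases:
\begin{itemize}
\item[(i)] two of the semi-axes are equal;
\item[(ii)] $a_1\leq\Lambda a_4$ and $a_3\leq(1+\delta)a_4$, where $\Lambda>1$ is arbitrary and $\delta>0$ depends only on $\Lambda$.
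\end{itemize}
\end{theo}

In particular, the ellipsoids of White's theorem contain infinitely many non planar \emph{immersed} minimal spheres if they are close enough to the unit sphere, and the area of $\Phi_N$ tends to $4\pi N$ as $\E$ tends to the unit sphere. Outside cases (i) and (ii) we do not rule out branch points. Nor do we when $a_1=a_2>a_3=a_4$, a case which needs a separate construction (Section \ref{secpairs}).

\medskip

The coordinates of a harmonic map into $\E$ are eigenfunctions of a weighted Laplacian, with eigenvalues $a_i^{-2}$. Conversely, Petrides \cite{Pet21} showed that critical metrics for combinations of eigenvalues give minimal surfaces in ellipsoids. In \cite{Pet23a}, and in \cite{Pet23b} for free boundary disks, the ellipsoid is an output of the optimization. Since we need to prescribe it, we fix the four eigenvalues and maximize the mass of the weight. As in the equivariant optimization of \cite{KKMS24}, symmetries separate the coordinates. The proof of Theorem \ref{theoN} has four parts.
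\begin{itemize}
\item[\textbf{(1)}] On a cylinder of finite length, there is a maximal density which comes from a harmonic map into $\E$.
\item[\textbf{(2)}] As the length tends to infinity, these maps converge to a chain of minimal spheres.
\item[\textbf{(3)}] The chain has only one link, and this link is not planar.
\item[\textbf{(4)}] In cases (i) and (ii), it has no branch point.
\end{itemize}

\textbf{(1)}: Two coordinates $y_1,y_2$ are ground states in odd symmetry classes. The two others $u,v$ are invariant, with eigenvalues $\alpha<\beta$. We allow $N$ invariant eigenvalues below $\alpha$ and $N+1$ below $\beta$. The ground state conditions prevent concentration. They also force the invariant eigenvalues to be simple, so that the target is $\R^4$ and not a larger space.

\textbf{(2)}: We use the Neumann condition at the ends of the cylinder. It gives a sign to the Hopf differential, which implies that consecutive links touch.

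\textbf{(3)}: Since the links touch, either $u$ vanishes on all of them or it vanishes on none. In the second case each link has more eigenvalues below $\beta$ than below $\alpha$, while the total excess is at most one. A similar count excludes the first case. This is where we use that $\E$ is not round.

\textbf{(4)}: We study the nodal set of a linear combination of $y_1$ and $y_2$. This is how branch points are excluded in \cite{Pet23b}, where the two eigenvalues are equal.

\section{Equivariant harmonic maps into an ellipsoid}

\subsection{Notations}
Until the end of Section \ref{seclong} we assume that $a_1>a_2$ or $a_3>a_4$. After a dilation, $a_1=1$ and $a_4\geq\Lambda^{-1}$. The constants $C$ and $K$ depend only on $\Lambda$. We reorder the coordinates as $x=(u,v,y)$ with $y=(y_1,y_2)$, so that
$$ \E=\{\langle Ax,x\rangle=1\},\qquad A=\operatorname{diag}(\alpha,\beta,\gamma_1,\gamma_2),\qquad 1\leq A\leq\Lambda^2, $$
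and so that one of the following holds:
\begin{itemize}
\item[(I)] $\alpha<\beta<\gamma_1<\gamma_2$, if the four semi-axes are distinct;
\item[(II)] $\alpha<\beta$ and $\gamma_1=\gamma_2$, otherwise.
\end{itemize}

We use coordinates $(t,\theta)\in\R\times\Sp^1$ and $\Delta=\partial_t^2+\partial_\theta^2$. The letter $X$ denotes either the cylinder $C_T=[-T,T]\times\Sp^1$, always with the Neumann boundary condition, or the sphere $\Sp^2$ obtained by adding two poles to $\R\times\Sp^1$. The \emph{ends} of $X$ are its two boundary circles or its two poles. A map $\Phi:X\to\E$ is harmonic if
\begin{equation}\label{eqharm}
-\Delta\Phi=\rho A\Phi,\qquad \rho=\frac{\langle A\nabla\Phi,\nabla\Phi\rangle}{|A\Phi|^2}.
\end{equation}
We call $\rho$ the density of $\Phi$. It satisfies $\int\rho=\int|\nabla\Phi|^2$.

Let $G$ be the group generated by $\theta\mapsto-\theta$ and $\theta\mapsto\pi-\theta$ in case (I), and let $G=O(2)$ in case (II). Let $H_0\subset H^1(X)$ be the space of $G$-invariant functions. Let $H_1$ (resp.\ $H_2$) be the space of functions with the same parities as $\cos\theta$ (resp.\ $\sin\theta$) under the two reflections above. A map $\Phi=(u,v,y)$ is \emph{equivariant} if $u,v\in H_0$ and $y_i\in H_i$, and if in addition $y=h(t)(\cos\theta,\sin\theta)$ in case (II).

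A \emph{density} is a $G$-invariant function $\rho\geq 0$ such that $\rho\,dt\,d\theta$ is bounded by a smooth area form of $X$. We set
$$ Q_{V}(f)=\int_X\left(|\nabla f|^2-Vf^2\right), $$
and we let $\ind_\lambda(\rho)$ be the index of $Q_{\lambda\rho}$ on $H_0$. We say that $\rho$ is \emph{stable} if
$$ Q_{\gamma_1\rho}\geq 0\text{ on }H_1\qquad\text{and}\qquad Q_{\gamma_2\rho}\geq0\text{ on }H_2. $$

Suppose that $\rho$ is stable and that $f\in H_1\setminus\{0\}$ satisfies $Q_{\gamma_1\rho}(f)\leq0$. Then $f$ and $|f|\operatorname{sgn}(\cos\theta)$ minimize $Q_{\gamma_1\rho}$ on $H_1$. By the strong maximum principle and the Hopf lemma, $f$ vanishes only on the curves $\{\cos\theta=0\}$ (poles included), and $\nabla f\neq0$ there. Such a \emph{ground state} is unique up to a factor, and it has the form $h(t)\cos\theta$ in case (II). The same holds in $H_2$.

We also recall from \cite{HW53} that near a zero, a non trivial solution of $-\Delta f=Vf$ with $V$ bounded is asymptotic to a non zero homogeneous harmonic polynomial.

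\subsection{Invariant eigenvalues are simple}
Let $\Omega=\{0\leq\theta\leq\frac{\pi}{2}\}\subset X$, including the poles if $X=\Sp^2$. Its \emph{sides} are $\{\theta=0\}$ and $\{\theta=\frac\pi2\}$. A \emph{crossing} is a simple arc of $\Omega$ which joins the two sides and avoids the ends. It separates the two ends in $\Omega$. The nodal domains of $f\in H_0$ are the components of $\{f\neq0\}\cap\Omega$.

\begin{cl}\label{clnodal}
Let $\rho$ be a stable density, let $0<\lambda\leq\beta$, and let $f\in H_0\setminus\{0\}$ solve $-\Delta f=\lambda\rho f$.
\begin{itemize}
\item[(a)] If $f$ changes sign, each of its nodal domains contains a crossing.
\item[(b)] $f$ has no zero on the ends of $X$. In particular, $f$ is unique up to a factor.
\end{itemize}
\end{cl}

\begin{proof}
(a) This is clear in case (II), where $f$ depends only on $t$. In case (I), suppose that a nodal domain $D$ misses the side $\{\theta=\frac\pi2\}$. Then $f\mathbf{1}_D$ extends by reflections to a function $F\in H_1$, and $Q_{\gamma_1\rho}(F)\leq Q_{\lambda\rho}(F)=0$. Hence $F$ is a ground state. This is impossible because $F$ vanishes on the other nodal domains. Using $H_2$, we see in the same way that $D$ meets the other side.

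(b) Suppose that $f$ vanishes at a point $x_0\in\Omega$ of an end. By \cite{HW53}, applied after even reflection if $X=C_T$, the point $x_0$ lies in the closure of two nodal domains $D$ and $D'$ of opposite signs. They contain disjoint crossings. One of these, say the one in $D'$, separates the other from $x_0$. Since $D$ is connected and disjoint from $D'$, this crossing separates $D$ from $x_0$, a contradiction. Finally, two independent solutions would have a non trivial combination vanishing at a point of an end.
\end{proof}

\subsection{Equivariant minimal spheres}

\begin{cl}\label{clsphere}
Let $\Phi=(u,v,y):\Sp^2\to\E$ be a non constant equivariant harmonic map whose density $\rho$ is stable.
\begin{itemize}
\item[(a)] The functions $y_1$ and $y_2$ are ground states, and $\Phi$ is prime.
\item[(b)] If $u\equiv0$ then $\ind_\beta(\rho)=1$. If $v\equiv0$ then $\ind_\alpha(\rho)=1$.
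\item[(c)] If $\Phi$ is planar then $u\equiv0$ or $v\equiv0$.
\end{itemize}
\end{cl}

\begin{proof}
(a) If $y_1\equiv0$, then $\Phi$ is invariant under $\theta\mapsto\pi-\theta$, so that $\partial_\theta\Phi=0$ on $\{\theta=\frac\pi2\}$. By conformality $d\Phi=0$ along this curve, whereas branch points are isolated. Hence $y_1\not\equiv0$, and likewise $y_2\not\equiv0$. By \eqref{eqharm} they are ground states. In particular $y$ vanishes only at the poles, and $\Phi$ has no branch point on the sides of $\Omega$ or at the poles.

Write $\Phi=\Psi\circ h$ with $h$ holomorphic. Then $h$ is unbranched at the poles, and the fiber of $h$ through a pole consists of poles. So $h$ has degree at most $2$. If the degree were $2$, the deck involution would exchange the poles and would have the form $(t,\theta)\mapsto(t_0-t,\theta_0-\theta)$. Such a map cannot preserve the signs of both $y_1$ and $y_2$. Hence $\Phi$ is prime.

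(b) Suppose that one of $u,v$ vanishes identically. Call $w$ the other one and $\lambda\in\{\alpha,\beta\}$ its eigenvalue. Then $\Phi$ is a branched cover of a planar sphere $P$. Each of the two points of $P\cap\{y=0\}$ has a single preimage, which is a pole and is not a branch point. So $\Phi$ is a diffeomorphism onto $P$. The reflection $w\mapsto-w$ of $P$ then gives an anticonformal involution $\tau$ of $\Sp^2$. It exchanges the poles, fixes $\{w=0\}$, preserves $\rho\,dt\,d\theta$ and $\Omega$, and commutes with $G$.

Constants give $\ind_\lambda(\rho)\geq1$. If $\ind_\lambda(\rho)\geq2$, there is a sign changing $\varphi\in H_0$ with $-\Delta\varphi=\mu\rho\varphi$ and $0<\mu<\lambda$. By Claim \ref{clnodal}, $\varphi\circ\tau=\pm\varphi$, and a given pole belongs to a nodal domain $D$ of $\varphi$. If $D$ met $\{w=0\}$, then $\varphi$ would be even and $D$ would contain both poles. It would then meet the crossings contained in the other nodal domains, which is absurd. So $D$ lies in one of the hemispheres $\{\pm w>0\}$. The first Dirichlet eigenvalue of these hemispheres for the weight $\rho$ is $\lambda$. This contradicts $\mu<\lambda$.

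(c) By parity and (a), an affine relation between the coordinates involves only $1$, $u$ and $v$. These functions solve the weighted eigenvalue equation with the distinct eigenvalues $0$, $\alpha$ and $\beta$, so one of them vanishes.
\end{proof}

\subsection{Branch points}

\begin{prop}\label{propbranch}
Let $\Phi$ be as in Claim \ref{clsphere}. In case (II), $\Phi$ is an immersion. In case (I), for every $K$ there is $\delta=\delta(\Lambda,K)>0$ such that $\Phi$ is an immersion if $\rho\leq K$ on $\R\times\Sp^1$ and $a_3\leq(1+\delta)a_4$.
\end{prop}

\begin{proof}
We already know that there is no branch point at the poles. In case (II), $\partial_\theta y\neq0$ at all the other points.

In case (I) we argue by contradiction, with a sequence of ellipsoids such that $\gamma_2/\gamma_1\to1$ and of maps with a branch point. After a translation in $t$ and a reflection, the branch point lies in $\{0\}\times(0,\frac\pi2)$. Divide $y_1$ by $y_1(0,0)$ and $y_2$ by $y_2(0,\frac\pi2)$. By the interior and boundary Harnack inequalities, a subsequence converges in $\mathcal{C}^1_{loc}(\R\times\Sp^1)$ to two solutions $Y_1,Y_2$ of the same equation
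$$ -\Delta Y=VY,\qquad 0\leq V\leq\Lambda^2K. $$
They are positive on $\{|\theta|<\frac\pi2\}$ and $\{0<\theta<\pi\}$ respectively, and they vanish on the boundaries of these sets. Their gradients vanish at a common point $q$ of the strip $S=\R\times[0,\frac\pi2]$, and $q$ is an interior point by the Hopf lemma. Choose $c>0$ such that $f=Y_2-cY_1$ vanishes at $q$. Note that $f<0$ on $\{\theta=0\}$ and $f>0$ on $\{\theta=\frac\pi2\}$.

\medskip

\textbf{Step 1:} Every component of $\{f>0\}\cap S$ meets $\{\theta=\frac\pi2\}$, and every component of $\{f<0\}\cap S$ meets $\{\theta=0\}$.

\medskip

\textbf{Proof of Step 1:} The two statements are symmetric. Let $D$ be a component of $\{f>0\}\cap S$ which misses $\{\theta=\frac\pi2\}$, and let $F=f\mathbf{1}_D$. Then $0\leq F\leq Y_2$ and $-\Delta F\leq VF$ in the interior of $S$. Let $M\in(0,1]$ be the supremum of $F/Y_2$. The function $g=MY_2-F$ is non negative and superharmonic, and it equals $MY_2$ on $\{\theta=\frac\pi2\}$. We use the Harnack inequality along this side and compare $g$ with a harmonic function on $[t-1,t+1]\times[0,\frac\pi2]$. This gives
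$$ g(t,\theta)\geq c_1M\,Y_2(t,\tfrac\pi2)\,\theta . $$
The boundary Harnack inequality and the gradient estimate give $Y_2(t,\theta)\leq c_2Y_2(t,\frac\pi2)\theta$. The constants $c_1,c_2>0$ do not depend on $t$. Hence $F\leq(1-c_1/c_2)MY_2$ on $S$, which contradicts the definition of $M$.

\medskip

\textbf{Conclusion:} By Step 1, $\{f>0\}\cap S$ is connected. Since $f$ vanishes at $q$ to order at least $2$, there are at least four sectors of alternating signs at $q$. Joining two positive sectors, we obtain a Jordan curve in $S$, contained in $\{f>0\}\cup\{q\}$, which encloses a negative sector. This sector cannot be joined to $\{\theta=0\}$ inside $\{f<0\}$, in contradiction with Step 1.
\end{proof}

\section{Optimization on a finite cylinder}

\subsection{Admissible densities}
We fix $N\geq2$. A density $\rho$ on $C_T$ is \emph{admissible} if it is stable and
$$ \ind_\alpha(\rho)\leq N,\qquad \ind_\beta(\rho)\leq N+1. $$
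Small constants are admissible. We let $m_T>0$ be the supremum of $\int_{C_T}\rho$ over admissible densities.

\begin{cl}\label{clmass}
Every admissible density satisfies
\begin{equation}\label{eqform}
\int_{C_T}\rho f^2\leq\int_{C_T}\left(|\nabla f|^2+f^2\right)\qquad\text{for all }f\in H^1(C_T).
\end{equation}
Moreover, $m_T\leq17\pi(N+1)$ and $\liminf_{T\to+\infty}m_T\geq8\pi Na_4^2$.
\end{cl}

\begin{proof}
If $f$ is invariant under the two reflections, we obtain \eqref{eqform} by adding the stability inequalities for $f\cos\theta$ and $f\sin\theta$. In general, we replace $f$ by the quadratic mean of its four reflected copies. This preserves $\int\rho f^2$ and $\int f^2$, and does not increase $\int|\nabla f|^2$.

For an interval $I$, let $f_I(t)=(1-\operatorname{dist}(t,I))_+$, so that $\int|\nabla f_I|^2\leq4\pi$. By \eqref{eqform}, a band of length $2$ has mass at most $12\pi$. If the total mass exceeded $17\pi(N+1)$, we could find $N+1$ bands $I\times\Sp^1$ of mass $5\pi$, separated by gaps of length $2$. The corresponding functions $f_I$ would have disjoint interiors of supports and $Q_{\alpha\rho}(f_I)<0$. This contradicts $\ind_\alpha(\rho)\leq N$.

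For the lower bound, fix $\eta\in(0,1)$. The cylinder $C_L$ with weight $\cosh^{-2}t$ is the unit sphere with two small caps removed. Its first non zero Neumann eigenvalue tends to $2$ as $L\to+\infty$, so it is at least $2(1-\eta)$ for large $L$. Let $\sigma=2(1-\eta)a_4^2\cosh^{-2}t$ on $C_L$. For $\lambda\leq a_4^{-2}$, the form $Q_{\lambda\sigma}$ is then non negative on the functions with $\int\sigma f=0$. When $T\geq NL$, we place $N$ translated copies of $\sigma$ side by side in $C_T$ and extend by zero. By Neumann bracketing the resulting density is admissible. Its mass tends to $8\pi N(1-\eta)a_4^2$ as $L\to+\infty$.
\end{proof}

\subsection{Maximal densities}

\begin{prop}\label{propT}
For every $T\geq1$ there is a smooth equivariant harmonic map $\Phi_T=(u_T,v_T,y_T):C_T\to\E$, with $\partial_t\Phi_T=0$ on $\partial C_T$, whose density $\rho_T$ is admissible and satisfies $\int\rho_T=m_T$. Moreover, $|\nabla\Phi_T|+\rho_T\leq K$ and
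\begin{equation}\label{eqactive}
u_T\not\equiv0\ \Rightarrow\ \ind_\alpha(\rho_T)=N,\qquad v_T\not\equiv0\ \Rightarrow\ \ind_\beta(\rho_T)=N+1.
\end{equation}
\end{prop}

The proof uses bounded densities, as in \cite{NS15}, and a penalization which leads to a Ginzburg--Landau equation, as in \cite{KS24}. Solutions on $C_T$ are extended by even reflections to $4T$-periodic solutions on $\R\times\Sp^1$.

\begin{proof}
Let $e_0(V,H_i)\leq e_1(V,H_i)\leq\cdots$ be the eigenvalues of $-\Delta-V$ on $H_i$. A density is admissible if and only if the four numbers
\begin{equation}\label{eqfour}
e_N(\alpha\rho,H_0),\quad e_{N+1}(\beta\rho,H_0),\quad e_0(\gamma_1\rho,H_1),\quad e_0(\gamma_2\rho,H_2)
\end{equation}
are non negative. They are continuous for the weak-$\star$ convergence of bounded sequences in $L^\infty$. For $\eps>0$, let $\mathcal{K}_\eps$ be the convex set of densities bounded by $\eps^{-1}$. The concave functional
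$$ F_\eps(\rho)=\int_{C_T}\left(\rho-\frac\eps2\rho^2\right) $$
therefore attains its maximum over the admissible elements of $\mathcal{K}_\eps$, at some $\rho=\rho_\eps\not\equiv0$.

\medskip

\textbf{Step 1:} There is a smooth equivariant map $\Phi=\Phi_\eps:C_T\to\R^4$, satisfying the Neumann condition, such that
\begin{equation}\label{eqGL}
-\Delta\Phi=\rho A\Phi,\qquad \eps\rho=1-\langle A\Phi,\Phi\rangle .
\end{equation}
A coordinate of $\Phi$ vanishes identically unless the corresponding number in \eqref{eqfour} is zero.

\medskip

\textbf{Proof of Step 1:} Those of the numbers \eqref{eqfour} which vanish are simple eigenvalues, by Claim \ref{clnodal} and the uniqueness of ground states. Let $f_1,\dots,f_r$ be associated eigenfunctions. Suppose that $\sigma\in\mathcal{K}_\eps$ satisfies $\int(\sigma-\rho)f_j^2<0$ for all $j$. By first order perturbation of simple eigenvalues, $\rho+s(\sigma-\rho)$ is admissible for small $s>0$. By maximality, $\int(\sigma-\rho)(1-\eps\rho)\leq0$. In other words, the convex set of vectors
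$$ \left(\int(\sigma-\rho)(1-\eps\rho),\ -\int(\sigma-\rho)f_1^2,\ \dots,\ -\int(\sigma-\rho)f_r^2\right),\qquad\sigma\in\mathcal{K}_\eps, $$
misses the open positive orthant. Separating these two sets, we find $c_0,\dots,c_r\geq0$, not all zero, such that
\begin{equation}\label{eqKKT}
\int(\sigma-\rho)\Big(c_0(1-\eps\rho)-\sum_{j=1}^rc_jf_j^2\Big)\leq0\qquad\text{for all }\sigma\in\mathcal{K}_\eps.
\end{equation}
No $f_j$ is constant, since $\rho\not\equiv0$, and so $\int\rho f_j^2>0$. The choice $\sigma=0$ then shows that $c_0\neq0$, and we may take $c_0=1$.

We take as coordinates of $\Phi$ suitable multiples of the $f_j$, or zero, so that $\langle A\Phi,\Phi\rangle$ is the $G$-average of $\sum c_jf_j^2$. In case (II) the ground states are $h(t)\cos\theta$ and $h(t)\sin\theta$, and we give them the same coefficient. By \eqref{eqKKT}, the function $1-\eps\rho-\langle A\Phi,\Phi\rangle$ is non positive where $\rho<\eps^{-1}$ and non negative where $\rho>0$. This means that $\eps\rho=(1-\langle A\Phi,\Phi\rangle)_+$.

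On the set where $\langle A\Phi,\Phi\rangle>1$ we have $\rho=0$, so that $\langle A\Phi,\Phi\rangle$ is subharmonic there. Since $\rho\not\equiv0$, the maximum principle shows that this set is empty. We obtain \eqref{eqGL}, and $\Phi$ is smooth by elliptic regularity.

\medskip

\textbf{Step 2:} For small $\eps$, we have $|\nabla\Phi_\eps|+\rho_\eps\leq K$.

\medskip

\textbf{Proof of Step 2:} We follow the Bochner method of \cite{CS89}, with $e=|\nabla\Phi|^2+\eps\rho^2$. From \eqref{eqGL},
\begin{equation}\label{eqrho}
\eps\Delta\rho=2\rho|A\Phi|^2-2\langle A\nabla\Phi,\nabla\Phi\rangle
\end{equation}
and
$$ \Delta|\nabla\Phi|^2=2|\nabla^2\Phi|^2-2\rho\langle A\nabla\Phi,\nabla\Phi\rangle+\eps|\nabla\rho|^2 . $$
Hence $\Delta e\geq4\rho^2|A\Phi|^2-6\Lambda^2\rho|\nabla\Phi|^2$. Where $\eps\rho\leq\frac12$ we have $|A\Phi|^2\geq\frac12$, and where $\eps\rho>\frac12$ we have $\rho\leq2e$. In both cases,
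$$ \Delta e\geq-Ce^2 . $$

Next, let $f\in\mathcal{C}^\infty_c(\R\times\Sp^1)$. We test \eqref{eqGL} against $f^2\Phi$ and use $|\Phi|\leq1$, $\eps\rho\leq1$ and \eqref{eqform}. We obtain
$$ \int f^2e\leq3\int\rho f^2+4\int|\nabla f|^2\leq7\int\left(|\nabla f|^2+f^2\right). $$
Points have zero capacity. So the integral of $e$ on a disk of radius $r$ tends to $0$ with $r$, uniformly in the center, in $\eps$, in $T$ and in $N$.

By the mean value inequality \cite[Lemma 4.3.2]{MS12}, if $\Delta e\geq-Ce^2$ on a disk $B$ and $\int_Be<\frac{\pi}{8C}$, then the value of $e$ at the center is at most $8$ times its average on $B$. We deduce that $e\leq C$ everywhere, with a new constant. In particular $\eps\rho\leq\sqrt{C\eps}\leq\frac12$ for small $\eps$. At a maximum point of $\rho$, \eqref{eqrho} then gives $\rho\leq2\Lambda^2|\nabla\Phi|^2\leq C$.

\medskip

\textbf{Conclusion:} Along a sequence $\eps\to0$, $\Phi_\eps\to\Phi_T$ in $\mathcal{C}^1$ and $\rho_\eps\to\rho_T$ in the weak-$\star$ sense. By \eqref{eqGL}, $\Phi_T$ takes its values in $\E$ and $-\Delta\Phi_T=\rho_TA\Phi_T$. So $\Phi_T$ is a smooth harmonic map with density $\rho_T$, and $\rho_T$ is admissible. For any admissible $\sigma$ and small $\eps$, we have $\int\rho_\eps\geq F_\eps(\rho_\eps)\geq F_\eps(\sigma)$. Hence $\int\rho_T=m_T$.

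If $u_T\not\equiv0$, then $e_N(\alpha\rho_\eps,H_0)=0$ for small $\eps$, so that $e_N(\alpha\rho_T,H_0)=0$. This eigenvalue is simple by Claim \ref{clnodal}, and therefore $\ind_\alpha(\rho_T)=N$. The same argument applies to $v_T$.
\end{proof}

\section{Long cylinders}\label{seclong}

We now let $T\to+\infty$, passing to subsequences without further mention. By Proposition \ref{propT} and elliptic regularity, all the derivatives of the maps $\Phi_T$ are bounded independently of $T$.

\subsection{Convergence to a chain of spheres}

\begin{prop}\label{propchain}
There are $m\geq1$ and points $t_1<\dots<t_m$ of $[-T,T]$, depending on $T$, whose distances to each other and to $\pm T$ tend to $+\infty$, with the following properties.
\begin{itemize}
\item[(a)] $\Phi_T(\cdot+t_j,\cdot)$ converges in $\mathcal{C}^\infty_{loc}(\R\times\Sp^1)$ to a non constant equivariant harmonic map $\Phi^j=(u^j,v^j,y^j):\Sp^2\to\E$, whose density $\rho^j$ is stable.
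\item[(b)] On each component of the complement of the bands $\{|t-t_j|\leq R\}$, the energy and the oscillation of $\Phi_T$ tend to $0$ as $T\to+\infty$ and then $R\to+\infty$.
\end{itemize}
In particular, $\Phi^j(+\infty)=\Phi^{j+1}(-\infty)$ for $j<m$, and $m_T\to\sum_j\int\rho^j$.
\end{prop}

\begin{proof}
We write $\Phi=\Phi_T$ and $\Theta(t)=\int_{\Sp^1}|\partial_\theta\Phi|^2d\theta$. Since $\Delta\Phi\perp\partial_t\Phi$, the quantity $\int_{\Sp^1}|\partial_t\Phi|^2d\theta-\Theta(t)$ does not depend on $t$. It is non positive at $t=T$ by the Neumann condition. Hence
\begin{equation}\label{eqhopf}
\int_{\Sp^1}|\partial_t\Phi|^2d\theta\leq\Theta(t)\qquad\text{for all }t.
\end{equation}
We now use a computation of \cite{SU81,Par96}. Since $\langle A\Phi,\partial_\theta^2\Phi\rangle=-\langle A\partial_\theta\Phi,\partial_\theta\Phi\rangle$, we have
$$ \Theta''=2\int_{\Sp^1}\left(|\partial_t\partial_\theta\Phi|^2+|\partial_\theta^2\Phi|^2-\rho_T\langle A\partial_\theta\Phi,\partial_\theta\Phi\rangle\right)d\theta . $$
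By the Poincar\'e inequality, $\Theta''\geq\Theta$ outside the set
$$ B_T=\left\{t\ ;\ \max_\theta\rho_T(t,\theta)\geq(2\Lambda^2)^{-1}\right\}. $$
On an interval $[s_1,s_2]$ disjoint from $B_T$, the maximum principle gives
$$ \Theta(t)\leq\Theta(s_1)e^{s_1-t}+\Theta(s_2)e^{t-s_2}. $$
With \eqref{eqhopf}, we deduce that
\begin{equation}\label{eqneck}
\int_{[s_1,s_2]\times\Sp^1}|\nabla\Phi|^2+\Big(\operatorname*{osc}_{[s_1,s_2]\times\Sp^1}\Phi\Big)^2\leq C\left(\Theta(s_1)+\Theta(s_2)\right).
\end{equation}

If $B_T$ were empty, the periodic function $\Theta$ would vanish and $\Phi$ would be constant, which contradicts $m_T>0$. The mass of $\rho_T$ within distance $1$ of a point of $B_T$ is bounded below, and $m_T$ is bounded above. We can thus choose $t_1<\dots<t_m$ in $B_T\cap[-T,T]$, at mutual distances tending to $+\infty$, such that $B_T\cap[-T,T]$ stays within a bounded distance of these points.

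The translated maps converge to non constant harmonic maps $\Phi^j$ of finite energy on $\R\times\Sp^1$. These extend smoothly to $\Sp^2$ \cite{SU81}, and they are conformal. If $t_j$ stayed at a bounded distance from $\pm T$, then $\Phi^j$ would be even with respect to a circle $\{t=t_\star\}$. By conformality, $d\Phi^j$ would vanish along this circle, which is impossible.

Functions with compact support in $\R\times\Sp^1$ are dense in $H^1(\Sp^2)$, so stability passes to the limit. This proves (a). Since $\Phi^j$ is smooth at the poles, $\Theta(t_j\pm R)\to0$ as $T\to+\infty$ and then $R\to+\infty$. So (b) follows from \eqref{eqneck}, which we apply to the reflected map for the two components adjacent to $\partial C_T$.
\end{proof}

\subsection{Spectral indices of the chain}

\begin{cl}\label{clindex}
For $\lambda\in\{\alpha,\beta\}$ and large $T$,
\begin{equation}\label{eqindex}
\sum_{j=1}^m\ind_\lambda(\rho^j)\leq\ind_\lambda(\rho_T).
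\end{equation}
Let $w=u$ if $\lambda=\alpha$ and $w=v$ if $\lambda=\beta$. If $w^j\not\equiv0$ for all $j$, then equality holds.
\end{cl}

\begin{proof}
Inequality \eqref{eqindex} follows by translating negative subspaces made of functions with compact support in $\R\times\Sp^1$.

Assume that $w^j\not\equiv0$ for all $j$, and set $k_j=\ind_\lambda(\rho^j)$. By Claim \ref{clnodal}, $w^j$ does not vanish at the poles, and $Q_{\lambda\rho^j}$ has exactly $k_j+1$ non positive eigenvalues on $H_0$. By Proposition \ref{propchain}, there are $R$ and $c>0$ such that, for large $T$, $|w_T|\geq c$ outside the interiors of the bands $K_j=\{|t-t_j|\leq R\}$.

Cut $C_T$ at the midpoints of the intervals $[t_j,t_{j+1}]$ into cylinders $Z_j\supset K_j$. For invariant functions $f\in H^1(Z_j)$, set
$$ q_j(f)=\int_{K_j}\left(|\nabla f|^2-\lambda\rho_Tf^2\right)-\int_{\partial K_j}\frac{\partial_\nu w_T}{w_T}f^2+\int_{Z_j\setminus K_j}w_T^2\left|\nabla\frac{f}{w_T}\right|^2, $$
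where $\nu$ is the outer normal of $K_j$. Integrating by parts with the equation of $w_T$ and the Neumann condition, we find that $Q_{\lambda\rho_T}=\sum_jq_j$ on $H_0$, and that $w_T$ lies in the kernel of each $q_j$. It is thus enough to show that $q_j$ has index at most $k_j$ for large $T$.

If not, then $q_j\leq0$ on a space $W_T$ of dimension $k_j+2$, spanned by $w_T$ and $k_j+1$ negative directions. By the trace inequality, every $f\in W_T$ satisfies
$$ \int_{K_j}|\nabla f|^2+\int_{Z_j\setminus K_j}w_T^2\left|\nabla\frac{f}{w_T}\right|^2\leq C'\int_{K_j}f^2, $$
with $C'$ independent of $T$. In particular the $L^2(K_j)$ norm is a norm on $W_T$. Choose an orthonormal basis and translate it by $t_j$. It converges weakly in $H^1_{loc}(\R\times\Sp^1)$ to an orthonormal family.

Let $f$ be in the span of this family. Then $f/w^j$ has finite Dirichlet energy near the poles, so that $f\in H^1(\Sp^2)$. By lower semicontinuity and the same integration by parts on $\Sp^2$, we get $Q_{\lambda\rho^j}(f)\leq0$. So $Q_{\lambda\rho^j}$ has at least $k_j+2$ non positive eigenvalues on $H_0$, a contradiction.
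\end{proof}

\subsection{Proof of Theorem \ref{theoN}}

\subsubsection{The chain has one link}
Suppose first that $u^j\equiv0$ for all $j$. Then no $v^j$ vanishes identically, because $y^j=0$ at the poles. By \eqref{eqactive}, Claim \ref{clindex} and Claim \ref{clsphere} (b),
$$ N+1=\ind_\beta(\rho_T)=\sum_j\ind_\beta(\rho^j)=m . $$
On the other hand, constants give $\ind_\alpha(\rho^j)\geq1$, so that $m\leq N$ by \eqref{eqindex}. This is a contradiction.

So $u^j\not\equiv0$ for some $j$. By Claim \ref{clnodal}, $u^j$ is non zero at both poles. Since consecutive links agree at their poles, the same holds for all $j$. By \eqref{eqactive} and Claim \ref{clindex},
$$ \sum_j\ind_\alpha(\rho^j)=N. $$
Now $\alpha$ is an invariant eigenvalue for the weight $\rho^j$, and $\alpha<\beta$. Hence $\ind_\beta(\rho^j)\geq\ind_\alpha(\rho^j)+1$. Summing over $j$ and using \eqref{eqindex}, we obtain $N+m\leq N+1$, that is, $m=1$.

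We set $\Phi_N=\Phi^1$ and $\rho=\rho^1$, so that $\ind_\alpha(\rho)=N\geq2$. By Claim \ref{clsphere}, $\Phi_N$ is prime and $v^1\not\equiv0$. Since also $u^1\not\equiv0$, $\Phi_N$ is not planar. We have $\rho\leq K$ with $K$ depending only on $\Lambda$. Proposition \ref{propbranch} then shows that $\Phi_N$ is an immersion in cases (i) and (ii).

\subsubsection{Area estimates}
By conformality, $2\operatorname{Area}(\Phi_N)=\int\rho=\lim m_T$. The lower bound in \eqref{eqarea} then follows from Claim \ref{clmass}.

For the upper bound, recall that $a_1=1$, so that $\alpha,\gamma_1,\gamma_2\geq1$. The form $Q_\rho$ has index at most $N$ on $H_0$, and it is non negative on $H_1$ and $H_2$. It is also non negative on the other symmetry classes. In case (I), the only other class consists of the functions which are odd under both reflections, and their restrictions to $\Omega$ are restrictions of functions of $H_1$. In case (II), $Q_\rho$ is non negative on the Fourier modes $e^{\pm i\theta}$, hence on all the non zero modes.

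Therefore, the $N$-th non zero eigenvalue of the metric $\rho(dt^2+d\theta^2)$ is at least $1$. Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP21} proved that $\lambda_N\cdot\operatorname{Area}\leq8\pi N$ for every metric on $\Sp^2$ with finitely many conical singularities. Hence $\int\rho\leq8\pi N$, which proves \eqref{eqarea}.

\subsubsection{The spheres are distinct}
Changing the signs of $y_1$ and $y_2$ if necessary, we assume that they are positive in the interior of $\Omega$. If $\Phi_N$ and $\Phi_{N'}$ have the same image, they differ by a conformal or anticonformal diffeomorphism of $\Sp^2$. It preserves the signs of $y_1$ and $y_2$, so it has the form $(t,\theta)\mapsto(t_0\pm t,\theta)$. It then preserves $H_0$ and $\ind_\alpha$, and $N=N'$. \qed

\section{Semi-axes equal in pairs}\label{secpairs}

We now assume that $a_1=a_2>a_3=a_4$, and we write
$$ \E=\{(z,x_3,x_4)\in\mathbb{C}\times\R^2\ ;\ \alpha|z|^2+\beta(x_3^2+x_4^2)=1\},\qquad\alpha<\beta . $$
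Claim \ref{clnodal} is no longer available. Instead, the rotations of the $z$-plane allow a direct minimization.

\subsection{An equivariant minimization}
The planar sphere $P=\E\cap\{x_4=0\}$ is a surface of revolution. It has a conformal harmonic parametrization
$$ \Psi(t,\theta)=(h(t)e^{i\theta},g(t),0), $$
with $h>0$ even and $g$ odd. Its density $\rho_0(t)$ satisfies $-h''+h=\alpha\rho_0h$.

Let $n$ be a large even integer and let $d=n-1$, which is prime to $2n$. Let $\mathcal{C}_n$ be the set of maps $\Phi=(z,x_3,x_4)\in H^1(\Sp^2,\E)$ such that
$$ \Phi\left(t,\theta+\tfrac\pi n\right)=\left(e^{i\pi d/n}z,\,x_3,\,-x_4\right)(t,\theta),\qquad\Phi(-t,\theta)=(z,-x_3,x_4)(t,\theta). $$
This set is weakly closed and contains no constant map. It contains $\Psi_d(t,\theta)=\Psi(d\cdot t,d\cdot\theta)$. So the energy has a non constant minimizer $\Phi^{(n)}$ in $\mathcal{C}_n$. By averaging variations over the finite symmetry group, we see that $\Phi^{(n)}$ is weakly harmonic. It is smooth by \cite{Hel91}.

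\begin{cl}\label{clpairs}
For large $n$, the image of $\Phi^{(n)}$ does not lie in a hyperplane.
\end{cl}

\begin{proof}
The vector field $\xi=(0,0,h(d\cdot t)\cos n\theta)$ along $\Psi_d$ is tangent to $\E$ and equivariant. The second variation of the energy in the direction $\xi$ is a positive multiple of
$$ \int_\R\left(h'^2+\frac{n^2}{d^2}h^2-\beta\rho_0h^2\right)=\left(\frac{n^2}{d^2}-1\right)\int_\R h^2-(\beta-\alpha)\int_\R\rho_0h^2 . $$
This is negative for large $n$. Hence $\Phi=\Phi^{(n)}$ has strictly less energy than $\Psi_d$.

Suppose that the image of $\Phi$ lies in a hyperplane. This hyperplane contains $0$, since $\int\rho\Phi=0$ by \eqref{eqharm}. The linear span of the image is invariant under the symmetry group, for which $\R^4=\mathbb{C}\oplus\R\oplus\R$ is a sum of pairwise non isomorphic irreducible representations. So one of $z$, $x_3$, $x_4$ vanishes identically.

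If $z\equiv0$, the conformal map $\Phi$ takes its values in a curve and is constant. If $x_3\equiv0$, then $\Phi$ is even in $t$, and $d\Phi$ vanishes along $\{t=0\}$ by conformality. Both cases are impossible.

If $x_4\equiv0$, then $\Phi$ is a holomorphic or antiholomorphic branched cover of $P$. By equivariance, it sends a pole of $\Sp^2$ to a point where $z=0$, with a local degree $k\equiv\pm d$ modulo $2n$. Since $d<n$, we have $k\geq d$. So the cover has degree at least $d$, and its energy is at least that of $\Psi_d$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{theomain}}
If $\E$ is round, all its minimal spheres are planar \cite{Alm66,Cal67}. If $a_1>a_2$ or $a_3>a_4$, Theorem \ref{theoN} provides non planar minimal spheres of arbitrarily large area, hence infinitely many non congruent ones.

In the remaining case, $\Phi^{(n)}$ covers a non planar minimal sphere by Claim \ref{clpairs}. Its image is invariant under the rotation $z\mapsto e^{2i\pi d/n}z$, which has order $n$. Suppose that these spheres fall into finitely many congruence classes. The group $O(2)\times O(2)$ of isometries of $\E$ normalizes each group of rotations of the $z$-plane. So the image of one of the spheres, say $\Phi$, is invariant under rotations of arbitrarily large order. Being closed, it is invariant under all the rotations $R$ of the $z$-plane.

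Consider the pairs $(R,\phi)$, where $\phi$ is a conformal or anticonformal diffeomorphism of $\Sp^2$ such that $R\circ\Phi=\Phi\circ\phi$. They form a compact group, since $\phi$ preserves the induced metric. Since $\Phi$ is prime, this group maps onto the circle of rotations, with finite kernel. Its identity component is therefore a circle acting conformally and non trivially on $\Sp^2$. After a reparametrization, it acts by translations in $\theta$.

Then $\rho$ and $w=(x_3,x_4)$ depend only on $t$, and $-w''=\beta\rho w$. The Wronskian $x_3x_4'-x_4x_3'$ is constant and tends to $0$ at the poles, so it vanishes. Hence $x_3$ and $x_4$ are linearly dependent and $\Phi$ is planar. This contradiction completes the proof. \qed

\end{document}
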